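# Inverse Probability Weighting over Long Follow-Up: Rank Calibration and the Limits of Double Robustness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Inverse probability weights are the usual correction for censoring and for departures from a treatment regime. When treatment is decided once, errors in the weights and in the outcome regression enter only through their product. We show that this protection is lost as follow-up is divided more finely, and that calibration can restore it. Suppose there are $T$ periods, and the user supplies outcome regressions with error $\epsilon$, weights with error $\delta$, and a ranking of the censoring hazards with error $\rho$. We prove that the minimax risk is of order $n^{-1/2}+\min\{\epsilon\rho,\,T\epsilon\delta,\,\delta\}$. Accurate curves alone therefore give no rate double robustness in continuous time, whatever estimator is used. Given an accurate ranking, a simple post-hoc calibration yields efficient inference uniformly in $T$. We also find the minimax rate for a survival probability when the conditional survival and censoring curves are $\beta$-Hölder in $d$ covariates. It is $n^{-1/2}+n^{-2\beta/(\beta+d)}$, so root-$n$ estimation requires $\beta\ge d/3$, against the threshold $d/4$ for missing data.

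**Keywords:** inverse probability weighting, calibration, censoring, double robustness, minimax rates

## 1 Introduction

### 1.1 Background

Augmented inverse probability weighted (AIPW) estimators combine estimated weights with an estimated outcome regression (Robins et al., 1994). For a single treatment decision, their bias is bounded by the product of the two estimation errors. Each nuisance can then be learned at a rate just faster than $n^{-1/4}$ (Chernozhukov et al., 2018). Van der Laan, Lin, Carone and Luedtke (2024) showed that isotonic calibration relaxes this requirement: the propensity score need only be accurate up to a monotone transformation. They suggest censoring weights as a further application.

With censoring or sustained treatment, a unit can leave at many times. The existing theory falls into two groups.

Fixed-horizon analyses bound the bias by a sum of products, one for each of $T$ periods (Bang and Robins, 2005; Luedtke et al., 2017; Rotnitzky et al., 2017). They treat $T$ as a constant, although daily records make it large.

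Continuous-time analyses replace the sum by a Stieltjes integral of one error against the other. Westling et al. (2024) and Wang, Ying and Xu (2024) assume that this integral is negligible. Rytgaard et al. (2022) work with accurate estimates of the intensities. Ying (2023) cautions that the integral is not controlled by the product of the uniform errors of the curves. This leaves open whether the difficulty belongs to AIPW or to the problem itself, and whether post-hoc calibration can remove it.

### 1.2 Contributions of this work

We answer both questions.

First, we give a post-hoc calibration that uses only a ranking of the units at risk in each period. The resulting AIPW estimator is efficient under a product-rate condition, with constants free of $T$ (Theorem 1). The link between score and hazard may change arbitrarily between periods, even when most periods contain no departure.

Second, we determine the minimax risk attainable from user-supplied estimates, including its dependence on $T$ (Theorem 2). The factor $T$ cannot be removed by any processing of accurate weights. In continuous time the product of errors becomes their minimum.

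Third, we show that the obstruction persists in classical smoothness models, and we find the exact rate there (Theorem 3). For missing data, the threshold for root-$n$ estimation is $\beta=d/4$ (Robins et al., 2009, 2017). For right-censored data it is $\beta=d/3$. To our knowledge, neither this threshold nor the rate in Theorem 2 has been obtained before.

Several ingredients come from earlier work. Our weights are a sequential form of subclassification (Rosenbaum and Rubin, 1984), which Wang et al. (2016) studied with many strata for one period. Redistribution of weight among similar units is due to Efron (1967) and Malani (1995), and comparison within risk sets appears in Li et al. (2001). Theorem 2 uses the structure-agnostic framework of Balakrishnan et al. (2023), in which Jin and Syrgkanis (2024) proved the product rate optimal for one period. Random-sign mixtures, and Taylor expansions estimated by U-statistics, go back to Birgé and Massart (1995), Kerkyacharian and Picard (1996) and Robins et al. (2008). The dyadic expansion of a Stieltjes integral is in the tradition of Young (1936).

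Section 2 describes the algorithm and Section 3 states the theorems. The appendices contain the proofs.

## 2 Methodology: calibrating weights over time

### 2.1 Notation

We observe $n$ independent copies of $O=(W_1,A_1,\dots,W_T,A_T,Y)\sim P$. Here $W_t$ holds the covariates at the start of period $t$, and $H_t=(W_1,\dots,W_t)$. The indicator $A_t$ equals one if the unit is uncensored and follows the regime of interest through period $t$, with $A_0=1$. Nothing is recorded once $A_t=0$. The outcome $Y\in[0,1]$ is seen if $A_T=1$. Define the hazard, the probability of remaining, and the weight by

$$\lambda_t=P(A_t=0\mid A_{t-1}=1,H_t),\qquad G_t=\prod_{j\le t}(1-\lambda_j),\qquad \alpha_t=A_t/G_t .$$

Set $\mu_{T+1}=Y$ and $\mu_t=E(\mu_{t+1}\mid A_t=1,H_t)$. The target is $\psi=E\mu_1$, the counterfactual mean under sequential ignorability. Its efficient influence function is

$$\varphi=\mu_1-\psi+\sum_{t=1}^T\alpha_t(\mu_{t+1}-\mu_t).$$

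The user may supply regressions $\hat\mu_t\in[0,1]$, probabilities $\hat G_t$ and real scores $s_t$, all functions of $H_t$. We treat these as fixed, which amounts to conditioning on a training sample. With $\|f\|_t^2=E\{A_{t-1}f(H_t)^2\}$, their errors are

$$\epsilon(P)=\max_t\|\hat\mu_t-\mu_t\|_t,\qquad \delta(P)=\max_t\|\hat G_t-G_t\|_t,\qquad \rho(P)=\sum_t\inf_{g\text{ nondecreasing}}\|\lambda_t-g\circ s_t\|_t .$$

The ranking error $\rho(P)$ is zero whenever the scores order the hazards correctly in each period.

### 2.2 Isotonic calibration in each period

The obvious extension of isotonic calibration refits it in every period and multiplies the resulting weights. This can be inconsistent even under completely random censoring.

Take $T\ge n^3$, $\lambda_t=1/T$, $s_t=W_1$ uniform on $[0,1]$, and $Y=1(W_1\le0.1)$. With probability tending to one, no two units leave in the same period. When unit $j$ leaves, the isotonic fit of the hazard is $1/m$ on the $m$ units at risk whose score is at least that of $j$, and zero below. A unit with $Y=1$ is therefore reweighted at most $\{0.1+o_p(1)\}n$ times. Each factor is $m/(m-1)$, with $m-1\ge\{0.9/e+o_p(1)\}n$. The weighted mean of $Y$ is thus at most $0.1\,e^{-1}e^{e/9}+o_p(1)$. This constant is below $0.05$, while $\psi=0.1$.

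The trouble is that a departure determines the bin used to correct for it. We therefore form the bins before seeing who leaves.

### 2.3 Rank-calibrated inverse probability weighting

> **Algorithm 1.** Set $k=\lceil n^{1/3}\rceil$ and $\alpha^*_{i0}=1$. For $t=1,\dots,T$:
>
> 1. Sort the risk set $\mathcal R_t=\{i:A_{i,t-1}=1\}$ by $s_t$, breaking ties by index.
> 2. Cut it into consecutive blocks with sizes between $k$ and $2k-1$. Use one block if $|\mathcal R_t|<k$.
> 3. For $i$ in block $B$, set $\alpha^*_{it}=\alpha^*_{i,t-1}A_{it}\,|B|\big/\sum_{j\in B}A_{jt}$, with $0/0=0$. Units not at risk have weight zero.

With $\hat\mu_{T+1}=Y$, the calibrated AIPW estimator is

$$\psi_n^*=\frac1n\sum_{i=1}^n\phi_i^*,\qquad \phi_i^*=\hat\mu_{i1}+\sum_{t=1}^T\alpha^*_{it}(\hat\mu_{i,t+1}-\hat\mu_{it}).$$

Let $\sigma_n^{*2}$ be the empirical variance of the $\phi_i^*$. To cross-fit, run the algorithm within each fold and average. Treatment effects are differences of two such estimators.

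## 3 Theoretical properties

### 3.1 Estimation error and efficiency guarantees

We use one condition on the data-generating distribution.

**(C1)** *Positivity:* There are constants $\bar\lambda_t\in[0,1)$ and $\eta\in(0,1)$ with $\lambda_t\le\bar\lambda_t$ and $\prod_t(1-\bar\lambda_t)\ge\eta$.

**Theorem 1 (Efficiency at every horizon).** *Assume (C1), and write $\epsilon=\epsilon(P)$ and $\rho=\rho(P)$. There are a constant $C$ depending only on $\eta$, and an event $\mathcal E$ of probability at least $1-C/n$, such that*

$$E\Big[1_{\mathcal E}\,\frac1n\sum_i\max_t(\alpha^*_{it}-\alpha_{it})^2\Big]\le C(\rho^2+n^{-1/3}),\tag{1}$$

$$E\big[1_{\mathcal E}\,|\psi_n^*-\psi-P_n\varphi|\big]\le C\big\{\epsilon\rho+n^{-1/2}(\epsilon+\rho+n^{-1/6})\big\}.\tag{2}$$

*Let $T$ and $P$ vary with $n$, with $\eta$ fixed and $\operatorname{Var}\varphi$ bounded away from zero. If $\epsilon\to0$, $\rho\to0$ and $\epsilon\rho=o(n^{-1/2})$, then $\psi_n^*$ is asymptotically linear with influence function $\varphi$, and $\sqrt n(\psi_n^*-\psi)/\sigma_n^*\to_d N(0,1)$.*

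No smoothness in time or in the covariates is assumed. Suppose, for example, that $\lambda_t=g_t\{s_0(H_t)\}$ for nondecreasing links $g_t$ with Lipschitz constants $O(\bar\lambda_t)$. Then $\rho=O(\max_t\|s_t-s_0\|_t)$, however the links vary with $t$.

If the ranking is exact, $\psi_n^*$ is root-$n$ consistent even with $\hat\mu_t\equiv0$. For $T=1$, the outcome rate $o_p(n^{-1/6})$ required in Theorem 3 of van der Laan et al. (2024) is not needed.

### 3.2 Minimax risk with user-supplied estimates

Given $(\hat\mu,\hat G,s)$, let $\mathcal P$ contain all $P$ with $\lambda_t\le1/T$, $\epsilon(P)\le\epsilon$, $\delta(P)\le\delta$ and $\rho(P)\le\rho$. Define

$$\mathfrak R=\sup_{\hat\mu,\hat G,s}\ \inf_{\hat\psi}\ \sup_{P\in\mathcal P}E_P|\hat\psi-\psi(P)| .$$

The infimum is over all estimators, which may use the supplied functions in any way. Since $\rho(P)\le1$ always holds here, $\rho=1$ means that no ranking is available.

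**Theorem 2 (The price of the horizon).** *For all $n\ge1$, $T\ge4$ and $\epsilon,\delta,\rho\in(0,1]$, up to universal constants,*

$$\mathfrak R\asymp n^{-1/2}+\min\{\epsilon\rho,\ T\epsilon\delta,\ \delta\}.$$

The first two terms in the minimum are attained by $\psi_n^*$, using the supplied scores and the hazards implied by $\hat G$, respectively. The last is attained by ordinary inverse weighting. In particular, $\psi_n^*$ is rate optimal when only a ranking and regressions are supplied ($\delta=1$).

Without a ranking, the risk is of order $n^{-1/2}+\min\{T\epsilon\delta,\epsilon,\delta\}$. At the familiar accuracy $\epsilon=\delta=n^{-1/4}$, it exceeds the parametric rate by the factor $\min(T,n^{1/4})$. Once $T\ge\sqrt n$, root-$n$ estimation is possible only if one of the two nuisances is itself known to root-$n$ accuracy.

The mechanism is as follows. Within a short window, some covariate groups both leave and fail slightly early, and others do both slightly late. Their curves return to a common baseline at the end of the window, so the errors in the curves do not accumulate. The bias does accumulate, by about $\epsilon\delta$ per window.

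### 3.3 Right-censored data in continuous time

Let $W\in[0,1]^d$ have density $f$. An event time $D$ and a censoring time $L$ are independent given $W$, with survival functions $S(t\mid w)$ and $G(t\mid w)$. We observe $W$, $X=\min(D,L,1)$ and $\Delta=1(D\le L\wedge1)$. The target is $\psi=P(D>1)$.

**Corollary 1 (Loss of rate double robustness).** *Suppose both conditional hazards are at most one. Suppose also that curves $\hat S$ and $\hat G$ are supplied, with errors at most $\epsilon$ and $\delta$ uniformly in $(t,w)$, where $\epsilon,\delta\in(0,1]$. The minimax risk, defined as in Section 3.2, is of order $n^{-1/2}+\min(\epsilon,\delta)$.*

We next replace the supplied curves by smoothness. For $\beta>0$ and $\Gamma\ge2$, let $\mathcal H(\beta,\Gamma)$ be the model defined by two conditions.

**(D1)** *Boundedness:* Both conditional hazards are at most $\Gamma$ on $[0,1]$, and $f\ge1/\Gamma$.

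**(D2)** *Smooth curves:* For every $t\in[0,1]$, the functions $f$, $S(t\mid\cdot)$ and $G(t\mid\cdot)$ have $\beta$-Hölder norm at most $\Gamma$.

Smoothness of the curves in the covariates is the kind of assumption used for conditional Kaplan–Meier estimation (Dabrowska, 1989).

**Theorem 3 (Minimax rate under censoring).** *For every $\beta>0$ and $d\ge1$, as $n\to\infty$,*

$$\inf_{\hat\psi}\ \sup_{P\in\mathcal H(\beta,\Gamma)}E_P|\hat\psi-\psi(P)|\ \asymp\ n^{-1/2}+n^{-2\beta/(\beta+d)}.$$

*Root-$n$ estimation is thus possible if and only if $\beta\ge d/3$.*

For $d/4<\beta<d/3$, a mean with missing outcomes can be estimated at the parametric rate, but a survival probability with equally smooth curves cannot. The optimal estimator uses finer resolution in the covariates at shorter time scales.

## 4 Conclusion

Over long follow-up, accurate weights and accurate regressions do not combine as they do for a single decision. An accurate ordering of the hazards restores the product rate, and block calibration attains it at every horizon.

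Our results assume positivity. Combining them with the weak-overlap theory of Dorn (2025) remains open. The estimator in Theorem 3 uses $\beta$, and we have not studied adaptation or unequal smoothness of the two curves. The results are theoretical, and we report no experiments.

## References

Balakrishnan, Kennedy and Wasserman (2023). The fundamental limits of structure-agnostic functional estimation. arXiv:2305.04116.

Bang and Robins (2005). Doubly robust estimation in missing data and causal inference models. *Biometrics* 61.

Birgé and Massart (1995). Estimation of integral functionals of a density. *Ann. Statist.* 23.

Chernozhukov et al. (2018). Double/debiased machine learning for treatment and structural parameters. *Econom. J.* 21.

Dabrowska (1989). Uniform consistency of the kernel conditional Kaplan–Meier estimate. *Ann. Statist.* 17.

Dorn (2025). How much weak overlap can doubly robust t-statistics handle? arXiv:2504.13273.

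Efron (1967). The two sample problem with censored data. *Proc. Fifth Berkeley Symp.*

Jin and Syrgkanis (2024). Structure-agnostic optimality of doubly robust learning for treatment effect estimation. arXiv:2402.14264.

Kerkyacharian and Picard (1996). Estimating nonquadratic functionals of a density using Haar wavelets. *Ann. Statist.* 24.

Li, Propert and Rosenbaum (2001). Balanced risk set matching. *JASA* 96.

Luedtke, Sofrygin, van der Laan and Carone (2017). Sequential double robustness in right-censored longitudinal models. arXiv:1705.02459.

Malani (1995). A modification of the redistribution to the right algorithm using disease markers. *Biometrika* 82.

Robins, Li, Mukherjee, Tchetgen Tchetgen and van der Vaart (2017). Minimax estimation of a functional on a structured high-dimensional model. *Ann. Statist.* 45.

Robins, Li, Tchetgen Tchetgen and van der Vaart (2008). Higher order influence functions and minimax estimation of nonlinear functionals. *IMS Collections* 2.

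Robins, Rotnitzky and Zhao (1994). Estimation of regression coefficients when some regressors are not always observed. *JASA* 89.

Robins, Tchetgen Tchetgen, Li and van der Vaart (2009).Ref. Semiparametric minimax rates. *Electron. J. Statist.* 3.

Rosenbaum and Rubin (1984). Reducing bias in observational studies using subclassification on the propensity score. *JASA* 79.

Rotnitzky, Robins and Babino (2017). On the multiply robust estimation of the mean of the g-functional. arXiv:1705.08582.

Rytgaard, Gerds and van der Laan (2022). Continuous-time targeted minimum loss-based estimation of intervention-specific mean outcomes. *Ann. Statist.* 50.

van der Laan, Lin, Carone and Luedtke (2024). Stabilized inverse probability weighting via isotonic calibration. arXiv:2411.06342.

Wang, Ying and Xu (2024). Doubly robust estimation under covariate-induced dependent left truncation. *Biometrika* 111.

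Wang, Zhang, Richardson and Zhou (2016). Robust estimation of propensity score weights via subclassification. arXiv:1602.06366.

Westling, Luedtke, Gilbert and Carone (2024). Inference for treatment-specific survival curves using machine learning. *JASA* 119.

Ying (2023). A cautionary note on doubly robust estimators involving continuous-time structure. arXiv:2302.06739.

Young (1936). An inequality of the Hölder type, connected with Stieltjes integration. *Acta Math.* 67.

## Appendix A. Notation and Lemmas

### A.1 Notation

Constants $c$, $C$ and those hidden in $\lesssim$ depend only on $\eta$ in the proof of Theorem 1, and only on $(\beta,d,\Gamma)$ in the proof of Theorem 3.

Let $\mathcal F_t$ be generated by all data up to and including the $W_{it}$, and let $\mathcal F_t^+$ also contain the $A_{it}$. Given $\mathcal F_t$, the $A_{it}$ with $i\in\mathcal R_t$ are independent Bernoulli$(1-\lambda_{it})$ variables. Given $\mathcal F_t^+$, the variables $A_{it}(\mu_{i,t+1}-\mu_{it})$ are independent with mean zero. Condition (C1) gives $\bar\lambda_t\le1-\eta$ and $\sum_t\bar\lambda_t\le\Lambda:=\log(1/\eta)$.

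For $i\in\mathcal R_t$ with block $B$, put
$$q_{it}=|B|^{-1}\sum_{j\in B\setminus\{i\}}(1-A_{jt}),$$
so that $\alpha^*_{it}=\alpha^*_{i,t-1}A_{it}/(1-q_{it})$.

We analyze bounded auxiliary weights $\tilde\alpha_{it}=\tilde\alpha_{i,t-1}A_{it}\kappa_{it}$, with $\tilde\alpha_{i0}=1$. Let $M=\exp\{(4\Lambda+2)/\eta\}$. Call period $t$ *regular* if $|\mathcal R_t|\ge k$ and $\tilde\alpha_{ij}\le M$ for all $i$ and all $j<t$. This event belongs to $\mathcal F_t$. Set

$$\kappa_{it}=\begin{cases}1/\max(1-q_{it},\eta/2)&\text{if $t$ is regular},\\ 1/(1-\lambda_{it})&\text{otherwise.}\end{cases}$$

The regular periods form an initial segment. Hence $1\le\kappa_{it}\le2/\eta$ and $\tilde\alpha_{it}\le2M/\eta^2$.

### A.2 Lemmas

**Lemma 1 (Auxiliary weights).** *The event $\mathcal E=\{\tilde\alpha_{it}=\alpha^*_{it}\text{ for all }i,t\}$ has probability at least $1-C/n$.*

*Proof.* If $q_{it}>1-\eta/2$, at least $|B|/2$ other members of the block leave. The conditional probability of this event is therefore at most $2/|B|$ times the sum over $j$ of the probability that $j$ leaves and more than $(1-\eta/2)|B|-1$ others do. Independence and Hoeffding's inequality give

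$$P(q_{it}>1-\eta/2\mid\mathcal F_t)\lesssim\bar\lambda_te^{-c|B|}.\tag{3}$$

Summing over $i$ and $t$, the truncation in $\kappa$ is active in some regular period with probability at most $Cne^{-ck}$.

In a regular period, $\log\kappa_{it}\le2q_{it}/\eta$ and
$$E(e^{kq_{it}}\mid\mathcal F_t)\le\exp\{|B|\bar\lambda_t(e^{k/|B|}-1)\}\le e^{2k\bar\lambda_t}.$$
By Markov's inequality, the sum of $q_{it}$ over regular periods exceeds $2\Lambda+1$ with probability at most $e^{-k}$. Otherwise $\tilde\alpha_{it}\le M$ throughout those periods.

Finally, $|\mathcal R_T|$ stochastically dominates a Binomial$(n,\eta)$ variable, so $P(|\mathcal R_T|<k)\lesssim e^{-cn}$. Outside these exceptional events, every period is regular and no truncation occurs. ∎

Fix nondecreasing functions $g_t$ with values in $[0,\bar\lambda_t]$, and let $\rho_t=\|\lambda_t-g_t\circ s_t\|_t$. Clipping to this range does not increase the error, so $\sum_t\rho_t$ can be made arbitrarily close to $\rho(P)$.

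Put $e_{it}=|\lambda_{it}-g_t(s_{it})|$. Let $\bar e_B$ be its average over the block $B$ of unit $i$, and let $o_B$ be the oscillation of $g_t(s_{jt})$ over $j\in B$. Define

$$u_{it}=e_{it}+\bar e_B+o_B+\bar\lambda_t/n,\qquad Z_{it}=A_{it}\kappa_{it}-1,$$

with both equal to zero for $i\notin\mathcal R_t$. The blocks are consecutive in the score, so $\sum_Bo_B\le\bar\lambda_t$. With sums over $\mathcal R_t$,

$$\sum_i\bar e_B^2\le\sum_ie_{it}^2,\qquad \sum_io_B\le2k\bar\lambda_t,\qquad\sum_io_B^2\le2k\bar\lambda_t^2.\tag{4}$$

**Lemma 2 (One period).** *For any $\mathcal F_t$-measurable numbers $x_i$:*

*(a) $|E(Z_{it}\mid\mathcal F_t)|\lesssim u_{it}$ and $E(|Z_{it}|\mid\mathcal F_t)\lesssim\bar\lambda_t$;*

*(b) $\operatorname{Var}(\kappa_{it}\mid\mathcal F_t)\lesssim\bar\lambda_t/k$ and $\operatorname{Var}(\sum_ix_iZ_{it}\mid\mathcal F_t)\lesssim\bar\lambda_t\sum_ix_i^2$.*

*Proof.* The claims are immediate in a period that is not regular, so suppose $t$ is regular. Then $\kappa_{it}$ is conditionally independent of $A_{it}$, and it is a $4/\eta^2$-Lipschitz function of $q_{it}$.

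(a) Suppose first that every hazard in the block equals $g=g_t(s_{it})$. The formula for the mean of the reciprocal of one plus a binomial variable gives
$$(1-g)\,E\{(1-q_{it})^{-1}\}=1-g^{|B|}.$$
Since $(1-q_{it})^{-1}\le|B|$, (3) shows that truncation changes this by at most $C\bar\lambda_t|B|e^{-c|B|}$. As $|B|\ge n^{1/3}$, we obtain $|(1-g)E\kappa_{it}-1|\lesssim\bar\lambda_t/n$.

For general hazards, couple the departures with these through common uniform variables. This changes $E(A_{it}\kappa_{it}\mid\mathcal F_t)$ by at most
$$C\Big\{|\lambda_{it}-g|+|B|^{-1}\sum_{j\in B}|\lambda_{jt}-g|\Big\}\lesssim e_{it}+\bar e_B+o_B.$$
The second claim follows from $|Z_{it}|\le1-A_{it}+Cq_{it}$.

(b) Changing one $A_{jt}$ changes $\kappa_{it}$ by at most $C/|B|$ for $i$ in the same block. It changes $\sum_ix_iZ_{it}$ by at most $C(|x_j|+|B|^{-1}\sum_{i\in B}|x_i|)$. By the Efron–Stein inequality, each variance is at most $\bar\lambda_t$ times the sum over $j$ of the squared changes. ∎

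Both lower bounds use the following construction in the model of Section 3.3. Let $W$ be uniform, and divide its domain into $\nu$ cells of equal volume. Fix an integer $m\ge1$ and a length $\ell\in[1/(8m),1/(4m)]$. Put $\gamma=1/(100m)$ and $x_j=1-2j\gamma$.

Divide $[0,4m\ell]$ into windows $j=0,\dots,m-1$, each made of four phases of length $\ell$. Let $a(w),b(w)\in[0,\gamma/2]$, and attach a sign $\xi$ to each pair of a cell and a window. Under $P_\xi$, both curves equal $x_j$ at the start of window $j$. In each phase, one curve falls linearly and the other is constant:

| Phase | Falling curve | Size of fall | Probability of exit, given $W$ |
|---|---|---|---|
| 1 | $G$ | $\gamma-\xi b$ | $x_j(\gamma-\xi b)$ |
| 2 | $S$ | $\gamma-\xi a$ | $(x_j-\gamma+\xi b)(\gamma-\xi a)$ |
| 3 | $G$ | $\gamma+\xi b$ | $(x_j-\gamma+\xi a)(\gamma+\xi b)$ |
| 4 | $S$ | $\gamma+\xi a$ | $(x_j-2\gamma)(\gamma+\xi a)$ |

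Both curves are constant from time $4m\ell$ to time one. Write $S^0$ and $G^0$ for the curves when $a=b=0$. Let $\bar P$ be the law of one observation, averaged over independent uniform signs.

**Lemma 3 (Hidden signs).**

*(a) The law $\bar P$ arises from conditionally independent censoring, with curves $\bar S,\bar G$ that are linear in each phase. With $z_j=ab/(x_j-\gamma)^2$, at phase endpoints*
$$\bar S=S^0\prod(1+z_j),\qquad \bar G=G^0\prod(1+z_j)^{-1},$$
*where the products run over completed second and third phases, respectively. All hazards under $P_\xi$ and $\bar P$ are at most one.*

*(b) If $\nu m\ge n^2$, every estimator of $\psi$ has absolute risk at least $\frac m5\int ab\,dw$ under $\bar P$ or under some $P_\xi$.*

*Proof.* (a) Averaging the last column over $\xi$ moves mass $ab$ from phase 2 to phase 3, relative to $a=b=0$, and changes nothing else. Exit times remain uniform within phases. The probability of being at risk after phase 2 becomes $(x_j-\gamma)^2(1+z_j)$, and it is unchanged at the other endpoints. Only one type of exit occurs in each phase, so this gives the stated curves.

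In every case, the conditional density of the exit time is at most $2\gamma/\ell\le0.16$, and the probability of being at risk is at least $0.98^2$. This bounds the hazards.

(b) We have $\psi(P_\xi)=0.98$ for every $\xi$. By (a), $\psi(\bar P)\ge0.98\,(1+m\int ab)$.

The probability of exit in window $j$ is $4\gamma(x_j-\gamma)$, whatever $w$ and $\xi$ are. The covariates and exit windows therefore have the same law under all the hypotheses. Given these, a unit's exit phase depends only on the sign of its own cell and exit window.

The mixture of the $P_\xi^n$ can thus be coupled to agree with $\bar P^n$ unless two units share both a cell and an exit window. This has probability at most $\binom n2\,16m\gamma^2/\nu\le1/2$. By Le Cam's two-point bound, the larger risk is at least one quarter of the difference between the targets. ∎

## Appendix B. Proofs of Theorems

### B.1 Proof of Theorem 1

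*Weights.* Let $V_{it}$ be the product of $(1-\lambda_{ij})\kappa_{ij}$ over periods $j\le t$ with $i\in\mathcal R_j$. It is bounded, and $|\tilde\alpha_{it}-\alpha_{it}|\le|V_{it}-1|/\eta$. By Lemma 2, its increment in period $t$ has conditional mean $O(u_{it})$ and conditional variance $O(\bar\lambda_t/k)$. Doob's inequality gives

$$E\max_t(V_{it}-1)^2\lesssim k^{-1}+E\Big(\sum_tu_{it}\Big)^2 .$$

By (4), $(n^{-1}\sum_iEu_{it}^2)^{1/2}\lesssim\rho_t+\bar\lambda_t\sqrt{k/n}$. Average over $i$, apply Minkowski's inequality, and let $\sum_t\rho_t\downarrow\rho$. This yields

$$\frac1n\sum_iE\max_t(\tilde\alpha_{it}-\alpha_{it})^2\lesssim\rho^2+\frac1k+\frac kn,\tag{5}$$

which proves (1).

*Decomposition.* Let $\tilde\phi_i$ be $\phi_i^*$ computed with $\tilde\alpha$. Summation by parts gives $\tilde\phi_i-\psi-\varphi(O_i)=I_i+J_i$, where

$$I_i=\sum_t(\tilde\alpha_{it}-\alpha_{it})(\mu_{i,t+1}-\mu_{it}),\qquad J_i=\sum_t\tilde\alpha_{i,t-1}Z_{it}(\mu_{it}-\hat\mu_{it}).$$

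*The first term.* The summands of the $I_i$ are orthogonal across both $i$ and $t$. Let $X_{it}=\max_{j\le t}(\tilde\alpha_{ij}-\alpha_{ij})^2$, which is $\mathcal F_t^+$-measurable. The martingale sum $\sum_{t\ge j}A_{it}(\mu_{i,t+1}-\mu_{it})$ telescopes to a number in $[-1,1]$. The sum of its squared terms therefore has conditional mean at most one given $\mathcal F_j^+$. Hence

$$EI_i^2\le E\sum_j(X_{ij}-X_{i,j-1})\sum_{t\ge j}A_{it}(\mu_{i,t+1}-\mu_{it})^2\le EX_{iT}.$$

By (5), $E(\sum_iI_i)^2=\sum_iEI_i^2\lesssim n(\rho^2+n^{-1/3})$.

*The second term.* Center the period-$t$ contribution to $\sum_iJ_i$ at its mean given $\mathcal F_t$. By Lemma 2(b), the resulting martingale has variance at most $Cn\epsilon^2\sum_t\bar\lambda_t\lesssim n\epsilon^2$. By Lemma 2(a), (4) and Cauchy–Schwarz, the sum of the conditional means has expected absolute value at most

$$C\sum_tE\sum_i|\mu_{it}-\hat\mu_{it}|\,u_{it}\lesssim\sum_t(n\epsilon\rho_t+k\bar\lambda_t).$$

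Together with the bound for the $I_i$, this proves (2).

*Studentization.* Each path $t\mapsto\tilde\alpha_{it}$ is bounded, and it is nondecreasing until it drops to zero. So $\sum_t\tilde\alpha_{i,t-1}|Z_{it}|\le C$. Cauchy–Schwarz and Lemma 2(a) give $EJ_i^2\lesssim\epsilon^2$. Therefore $n^{-1}\sum_i\{\phi_i^*-\psi-\varphi(O_i)\}^2\to_p0$.

Summation by parts also shows that $|\varphi|\le C$. It follows that $\sigma_n^{*2}-\operatorname{Var}\varphi\to_p0$. The Lindeberg central limit theorem and (2) complete the proof. ∎

### B.2 Proof of Theorem 2 and Corollary 1

*Upper bound.* Condition (C1) holds with $\eta=1/4$. By Theorem 1, $\psi_n^*$ clipped to $[0,1]$ has risk $O(n^{-1/2}+\epsilon\rho)$.

Clip $\hat G_t$ to $[1/4,1]$, which does not increase its error, and set $\hat G_0=1$. The score $s'_t=1-\hat G_t/\hat G_{t-1}$ satisfies
$$|s_t'-\lambda_t|\le4|\hat G_t-G_t|+4|\hat G_{t-1}-G_{t-1}|.$$
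Its ranking error is at most $8T\delta$, so it yields risk $O(n^{-1/2}+T\epsilon\delta)$. Finally, $E(A_TY/G_T)=\psi$, so $P_n(A_TY/\hat G_T)$ has risk $O(n^{-1/2}+\delta)$.

*Lower bound.* Taking no censoring, $\hat G_t=1$ and $Y=\hat\mu_t=W_1\in\{0,1\}$ embeds the estimation of a Bernoulli mean. Hence $\mathfrak R\gtrsim n^{-1/2}$.

For the other term, apply Lemma 3 with $\nu=n^2$ and

$$m=\lfloor\min(T/4,1/\epsilon)\rfloor,\qquad \ell=\frac{\lfloor T/(4m)\rfloor}T,\qquad a=\frac{\epsilon}{200},\qquad b=\frac{\min(\delta,\rho/m)}{200}.$$

Each phase consists of $\ell T$ whole periods of length $1/T$. Let $W_1=W$. Let $W_{t+1}$ indicate that the unit is event-free at time $t/T$, and let $Y$ be this indicator at time one. Units are never censored after their event. These data are a function of the continuous-time data and have the same target.

For event-free units,
$$G_t=G(t/T\mid w),\qquad \mu_t=\frac{S(1\mid w)}{S\{(t-1)/T\mid w\}},\qquad \lambda_t\le1/T.$$
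After an event, $\mu_t=\lambda_t=0$. Supply the $\hat\mu$ and $\hat G$ generated by $(S^0,G^0)$, and let $s_t$ indicate being event-free.

Under $P_\xi$, the curves differ from $(S^0,G^0)$ by at most $a$ and $b$. Under $\bar P$, both differ by at most $2mab\le\min(a,b)$. In either case $\epsilon(P)\le3a$ and $\delta(P)\le b$.

The ranking error under $\bar P$ is zero. Under $P_\xi$, the hazard differs from its baseline by at most $2b/(\ell T)$ in each of the $2m\ell T$ censoring periods, so $\rho(P_\xi)\le4mb$. All the hypotheses therefore lie in $\mathcal P$, and

$$\mathfrak R\gtrsim mab\gtrsim\min(m\epsilon\delta,\epsilon\rho)\gtrsim\min(T\epsilon\delta,\delta,\epsilon\rho).$$

*Corollary 1.* Use the same construction with $m=\lfloor1/\epsilon\rfloor$, $\ell=1/(4m)$ and $\rho=1$. This gives the lower bound $\min(\epsilon,\delta)$. The term $n^{-1/2}$ arises from two covariate groups with known, different survival probabilities and unknown proportions.

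The upper bound is attained by the better of $P_n\hat S(1\mid W)$ and $P_n\{1(X=1)/\hat G(1\mid W)\}$, with both curves clipped to $[e^{-1},1]$. ∎

### B.3 Proof of Theorem 3: lower bound

Covariate-free event hazards $1/2$ and $1/2+cn^{-1/2}$, with no censoring, give the term $n^{-1/2}$.

For the other term, let $1/h=\lceil n^{2/(\beta+d)}\rceil$. Use cubes of side $h$ as cells, with $m=\lceil h^{-\beta}\rceil$ and $\ell=1/(4m)$. Then $\nu m\ge n^2$. Fix a smooth nonzero function $\phi:(0,1)^d\to[0,1]$ with compact support. On the cube with lower corner $w_0$, set
$$a(w)=b(w)=c\,h^\beta\phi\{(w-w_0)/h\},$$
where $c\le1/400$.

At any fixed time, each curve of $P_\xi$ is a constant plus disjoint signed bumps. Its Hölder norm is at most $1+Cc$. By Lemma 3(a), each curve of $\bar P$ is a function of $y=ma(w)^2$ whose derivatives of every fixed order are bounded uniformly in $m$. The function $y$ has Hölder norm $O(c^2)$.

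For small $c$, all the hypotheses therefore belong to $\mathcal H(\beta,\Gamma)$. Lemma 3(b) gives risk at least $\frac m5\int a^2\asymp h^\beta\asymp n^{-2\beta/(\beta+d)}$. ∎

### B.4 Proof of Theorem 3: upper bound

Write $r_n=n^{-2\beta/(\beta+d)}$, and let $n$ be large. Split the sample in two and, at the cost of a constant, let each half have size $n$. The final estimator is clipped to $[0,1]$, and is set to zero if undefined.

**Step 1: representation and approximation.** For functions of time, let $\|u\|_{BV}$ be the supremum norm plus the total variation. We repeatedly use the integration-by-parts bound

$$\Big|\int u\,dv\Big|\le2\|u\|_{BV}\|v\|_\infty.\tag{6}$$

Define $F(w)=(R(\cdot,w),N(\cdot,w))$ by $R=fSG$ and $N(t,\cdot)=-f\int_0^tG\,dS$. With $F_O=(1(X\ge\cdot),\Delta1(X\le\cdot))$, we have $F(w)=f(w)E(F_O\mid W=w)$. Moreover,

$$\psi=\int\Phi\{F(w)\}\,dw,\qquad \Phi(R,N)=R(0)\exp\Big(-\int_0^1\frac{dN}R\Big).$$

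By (D1) and (D2), $R\ge c$, and $F$ is uniformly Lipschitz in time.

Let $p=3\lceil\beta\rceil$. For dyadic $h$, let $\Pi_h$ be the $L^2(dw)$ projection onto functions that are polynomials of degree at most $p$ on each dyadic cube of side $h$. Define $\Pi_h'$ in the same way with degree $2p$. Their kernels $K_h$ and $K_h'$ are $O(h^{-d})$, and vanish unless both arguments lie in one cube. Both projections are thus bounded in supremum norm, and they preserve Lipschitz bounds in time up to a constant. We claim that

$$\sup_{t,w}|F-\Pi_hF|\lesssim h^\beta.\tag{7}$$

On a cube, let $f_h,S_h,G_h$ be the projections of $f,S,G$ onto polynomials of degree at most $\lceil\beta\rceil$. Their errors are $O(h^\beta)$, and they are uniformly Lipschitz in time. The functions $f_hS_hG_h$ and $-f_h\int_0^tG_h\,dS_h$ are polynomials of degree at most $p$. They are within $O(h^\beta)$ of $R$ and $N$, the latter by (6). This proves (7).

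**Step 2: a pilot estimator.** Choose a dyadic $h_0\asymp(\log n/n)^{1/(2\beta+d)}$, and put $\zeta=h_0^\beta$. From the first half of the sample, form
$$\hat F(w)=(\hat R,\hat N)=n^{-1}\sum_iK_{h_0}(w,W_i)F_{O_i}.$$
With probability at least $1-C/n$,

$$\sup_w\|\hat F(w)-F(w)\|_\infty\lesssim\zeta,\qquad\sup_w\|\hat F(w)\|_{BV}\lesssim1.\tag{8}$$

To see this, split each local basis polynomial into its positive and negative parts. Apply Bernstein's inequality to the corresponding averages, in every cube and on a time grid of mesh $1/n$. Monotonicity in time extends the bound between grid points, and (7) controls the bias. The variation bound follows from the bound on the number of observations in each cube.

From here on, condition on a pilot satisfying (8).

**Step 3: isolating the quadratic term.** Choose a dyadic $h_1\asymp n^{-1/d}$. Put $\Pi=\Pi_{h_1}$, $\tau=h_1^\beta$ and $U=(U_R,U_N)=F-\Pi F$. Then $U=O(\tau)$, and $U$ is uniformly Lipschitz in time. Expanding $1/R$ around $1/\Pi R$ gives

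$$-\int\frac{dN}R=-\int\frac{d\Pi N}{\Pi R}+\Big\{\int\frac{U_R\,d\Pi N}{(\Pi R)^2}-\int\frac{dU_N}{\Pi R}\Big\}+\int\frac{U_R\,dU_N}{(\Pi R)^2}+O(\tau^2).$$

The term in braces is $O(\tau)$ by (6), and the last integral is also $O(\tau)$. Exponentiate, multiply by $R(0)$, and integrate over $w$. This yields

$$\psi=\Theta+Q+O(\tau^2),\tag{9}$$

where, with $\omega(t,w)=f(w)S(1\mid w)/R(t,w)^2$,

$$\Theta=\int\big\{\Phi(\Pi F)+\Phi'(\Pi F)[U]\big\}\,dw,\qquad Q=\int\!\!\int_0^1\omega\,U_R\,dU_N\,dw .$$

**Step 4: estimating $\Theta$.** Fix $w$. For complex $z,z'$ of modulus at most $\zeta^{-1/2}$, let $V=z(\Pi F-\hat F)+z'U$. Then $\|V\|_\infty\lesssim\zeta^{1/2}$ and $\|V\|_{BV}\lesssim\zeta^{-1/2}$. By (6) and (8),

$$\int\frac{d(\hat N+V_N)}{\hat R+V_R}-\int\frac{d\hat N}{\hat R}=\int\frac{dV_N}{\hat R}+\int\Big(\frac1{\hat R+V_R}-\frac1{\hat R}\Big)d(\hat N+V_N)=O(1).$$

So $\Phi(\hat F+V)$ is analytic and bounded on this polydisc. By Cauchy's estimate, its coefficient $c_{jl}$ of $z^jz'^l$ is $O(\zeta^{(j+l)/2})$. The integrand of $\Theta$ equals $\sum_{j\ge0}(c_{j0}+c_{j1})$. Truncating this series at a fixed order, depending only on $\beta$ and $d$, costs $O(n^{-1/2})$.

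The map $\Phi$ is also analytic and bounded on a $BV$ ball of fixed radius around $\hat F(w)$. Its derivatives there are consequently bounded multilinear forms in the $BV$ norm. Expanding $\Pi F-\hat F$ and $U=F-\Pi F$ writes the truncated integral as a known constant plus finitely many terms of the forms

$$\int M_w[\Pi F,\dots,\Pi F]\,dw\qquad\text{or}\qquad\int M_w[F,\Pi F,\dots,\Pi F]\,dw,$$

where $M_w$ is a known bounded $j$-linear form. By Fubini's theorem, these are the expectations of the kernels

$$\int M_w[F_{O_1},\dots,F_{O_j}]\prod_{i=1}^jK_{h_1}(w,W_i)\,dw\qquad\text{and}\qquad M_{W_1}[F_{O_1},\dots,F_{O_j}]\prod_{i=2}^jK_{h_1}(W_1,W_i).$$

Each kernel is $O(h_1^{-d(j-1)})$, and vanishes unless all its covariates lie in one cube. Its conditional mean given $l$ arguments therefore has second moment $O(h_1^{-d(l-1)})$. By Hoeffding's variance formula, the corresponding U-statistic has variance $O(\sum_{l=1}^jn^{-l}h_1^{-d(l-1)})=O(1/n)$.

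Thus $\Theta$ can be estimated with error $O(n^{-1/2})$. If $\beta\ge d/2$, then $Q=O(\tau)=O(n^{-1/2})$, and the proof is complete. Assume from now on that $\beta<d/2$.

**Step 5: expanding $Q$ over time scales.** Let $I$ be a dyadic time interval with left endpoint $t_I$ and halves $I^-$ and $I^+$. Write $u(I)$ for the increment of $u$ over $I$, and define

$$a_I(u,v)=\tfrac12\{u(I^-)v(I^+)-u(I^+)v(I^-)\}.$$

Approximate $\int\omega U_R\,dU_N$ by summing, over intervals of length $\ell$, the product of $\omega(t_I)$, the average of $U_R$ at the two endpoints, and $U_N(I)$. This sum is $O(\tau^2)$ for $\ell=1$, and it converges to the integral as $\ell\to0$.

Halving the mesh changes the sum by $\sum_{|I|=\ell}\omega(t_I)a_I(U_R,U_N)$, plus an error from updating $\omega$ on the right halves. Since $\omega$ is Lipschitz in time, that error is $O\{\tau\min(\tau,\ell)\}$. Summing over dyadic $\ell$ gives

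$$Q=\sum_\ell\sum_{|I|=\ell}\int\omega(t_I,w)\,a_I(U_R,U_N)\,dw+O(\tau^2\log n).$$

The increments of $U$ over an interval of length $\ell$ are $O\{\min(\tau,\ell)\}$, so

$$\sum_{|I|=\ell}|a_I(U_R,U_N)|\lesssim\min(\ell,\tau^2/\ell).\tag{10}$$

Set $\hat\omega(t,\cdot)=\Pi_{h_0}\{\Phi(\hat F)/\hat R(t,\cdot)^2\}$. The function $\omega(t,\cdot)$ is $\beta$-Hölder, so (6) and (8) give $\hat\omega-\omega=O(\zeta)$. By (10), replacing $\omega$ with $\hat\omega$ costs $O(\zeta\tau)$, and discarding the scales $\ell<r_n$ costs $O(r_n)$.

**Step 6: estimating each scale.** Fix $\theta\in(1/d,1/(2\beta))$. For dyadic $\ell\in[r_n,1]$, let $h(\ell)$ be the largest dyadic number not exceeding
$$\min\{h_1,\ r_n^{1/\beta}(\ell/r_n)^\theta\}.$$
At scale $\ell$, write $h=h(\ell)$ and replace $U$ by $\Pi_h'U=(\Pi_h'-\Pi)F$.

To bound the resulting bias, let $u$ and $v$ be time increments of $U_R$ and $U_N$, viewed as functions of $w$. Write $u=\Pi_hu+u_1$ and $v=\Pi_hv+v_1$, where $u_1,v_1=O(h^\beta)$ by (7). Both $\hat\omega\,\Pi_hu$ and $\hat\omega\,\Pi_hv$ lie in the range of $\Pi_h'$. By orthogonality,

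$$\int\hat\omega\,(uv-\Pi_h'u\,\Pi_h'v)\,dw=\int\hat\omega\,(u_1v_1-\Pi_h'u_1\,\Pi_h'v_1)\,dw=O(h^{2\beta}).$$

There are $1/\ell$ intervals at this scale, so its bias is $O\{r_n(\ell/r_n)^{2\beta\theta-1}\}$. Because $2\beta\theta<1$, these biases sum to $O(r_n)$.

Let $\bar K=K_h'-K_{h_1}$. The resulting scale-$\ell$ term is the expectation of

$$k_\ell(O,O')=\sum_{|I|=\ell}a_I\big(1(X\ge\cdot),\ \Delta'1(X'\le\cdot)\big)\int\hat\omega(t_I,w)\bar K(w,W)\bar K(w,W')\,dw .$$

A summand vanishes unless both units exit during $I$. Given the covariates, each does so with probability $O(\ell)$. The integral is bounded in absolute value by

$$Ch^{-d}\,1(W,W'\text{ share an $h$-cube})+Ch_1^{-d}\,1(W,W'\text{ share an $h_1$-cube}).$$

Hence $Ek_\ell^2\lesssim\ell h^{-d}$, and the conditional mean of $k_\ell$ given either argument is $O(\ell)$. The identity $n^2r_n^{d/\beta}=1/r_n$ then shows that its U-statistic has variance at most

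$$C\Big(\frac{\ell^2}n+\frac{\ell}{n^2h^d}\Big)\lesssim\frac\ell n+r_n^2\Big(\frac\ell{r_n}\Big)^{1-d\theta}.$$

Because $d\theta>1$, the standard deviations sum over dyadic $\ell$ to $O(n^{-1/2}+r_n)$.

**Step 7: conclusion.** Add these U-statistics to the estimator of $\Theta$. By (9), the total risk is

$$O\big(n^{-1/2}+r_n+\tau^2\log n+\zeta\tau\big).$$

The last two terms are $o(r_n)$, since $2\beta/d>2\beta/(\beta+d)$ and

$$\frac\beta d+\frac\beta{2\beta+d}-\frac{2\beta}{\beta+d}=\frac{2\beta^3}{d(2\beta+d)(\beta+d)}>0 .$$

The event on which (8) fails adds $O(1/n)$. ∎
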